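\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\site}[1]{\langle #1\rangle}
\newcommand{\Ea}{\mathcal{E}_1}
\newcommand{\Eb}{\mathcal{E}_2}

\title{Universal Turing machines\\ with eleven instructions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\begin{document}
\maketitle

\begin{abstract}
We construct universal Turing machines with state-symbol pairs $(2,6)$, $(3,4)$, $(5,3)$ and $(10,2)$. They are standard machines: the input is finite, the rest of the tape is blank, and they halt exactly when the simulated machine halts. The first two have 11 instructions and a state-symbol product of 12, half of the published records of 22 and 24. The number of state-symbol pairs for which universality is open falls from 39 to 10.
\end{abstract}

\section{Introduction}
In 1956 Shannon~\cite{Shannon} asked how few states and symbols a universal Turing machine needs. Minsky~\cite{Minsky62} reached 7 states and 4 symbols by simulating tag systems, and later records came from refinements of his method. The smallest published machines have state-symbol pairs $(2,18)$ and $(4,6)$, due to Rogozhin~\cite{Rogozhin}, $(3,9)$, due to Kudlek and Rogozhin~\cite{KR}, and $(5,5)$, $(6,4)$, $(9,3)$ and $(15,2)$, due to Neary and Woods~\cite{NWfour}. See~\cite{survey} for a survey, and~\cite{Yokoyama} for a recent list of the same records. The least product is 24 and the least number of instructions is 22. Rogozhin's $(4,6)$ machine attained both thirty years ago.

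Much smaller machines are known when the model is relaxed. Weakly universal machines start with a periodic word on each side of their input. Improving on Cook~\cite{Cook} and Wolfram~\cite{Wolfram}, Neary and Woods~\cite{NWweak} found such machines with pairs $(6,2)$, $(3,3)$ and $(2,4)$ by simulating Rule~110. Smith~\cite{Smith} showed that a $(2,3)$ machine of Wolfram simulates arbitrary computations from infinite, non-periodic initial tapes. None of these machines halts. It has been unclear how much of their advantage in size is due to these relaxations. We show that most of it can be had without them.

\begin{theorem}\label{thm:main}
The standard Turing machines $U_{2,6}$, $U_{3,4}$, $U_{5,3}$ and $U_{10,2}$ of Section~\ref{sec:machines} are universal. In particular, for each of them the halting problem on finite inputs is undecidable.
\end{theorem}

Table~\ref{tab:records} compares the new machines with the old ones. Each of the seven earlier pairs is superseded. The price is time. The earlier machines are polynomial time simulators~\cite{survey}, whereas our simulation is doubly exponential in the running time of a two-counter machine.

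\begin{table}[t]
\centering
\begin{tabular}{c@{\quad}c@{\quad}c@{\quad}|@{\quad}l}
new machine & product & instructions & supersedes\\ \hline
$(2,6)$ & 12 & 11 & $(2,18)$\\
$(3,4)$ & 12 & 11 & $(3,9)$, $(4,6)$, $(5,5)$, $(6,4)$\\
$(5,3)$ & 15 & 14 & $(9,3)$\\
$(10,2)$ & 20 & 18 & $(15,2)$\\ \hline
\end{tabular}
\medskip
\caption{Standard universal machines, given as (states, symbols).}\label{tab:records}
\end{table}

Our machines use neither tag systems nor Rule~110. They sweep over a row of bits and replace it by its running parities. This operation is linear, and a disturbance made at the growing right end of the row returns there after $1,2,4,8,\ldots$ sweeps. A few further instructions turn certain coincidences of these echoes into new disturbances. Section~\ref{sec:echo} shows that this alone is universal, and Section~\ref{sec:machines} gives the machines.

Several ingredients come from earlier work. Parity sweeps are central to Smith's analysis of Wolfram's machine, and the five instructions that $U_{2,6}$ and $U_{3,4}$ share are a close variant of five of that machine's six. Storing counters as prime exponents is due to Minsky~\cite{Minsky67}, and was also used by Conway~\cite{Conway}. Storing them in the position of a walker in a periodic maze is an idea of Kleine B\"uning and Ottmann~\cite{KBO}.

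\subsection{Preliminaries}
A standard Turing machine is deterministic and has one head on one bi-infinite tape, which is blank outside a finite part. It halts when no instruction is defined for its state and scanned symbol, so halting takes up an entry of its table. The machine $U_{m,n}$ has $m$ states and $n$ symbols. The entry $aLu_i$ means write $a$, move left and enter state $u_i$, and $\vdash^k$ denotes $k$ steps.

A machine $U$ is \emph{universal} if an algorithm maps each Turing machine $M$ and input to a finite configuration from which $U$ halts if and only if $M$ halts on that input. By~\cite{Minsky67} it suffices to do this for two-counter machines, whose instructions increment a counter, decrement it with a test for zero, or halt.

All series have coefficients in $\mathbb{F}_2$. We use variables $x$ and $z$ related by
\[
x=z+z^2,\qquad z=x+x^2+x^4+x^8+\cdots .
\]
A power series in either is a power series in the other, and $z^{2^i}=\sum_{j\ge i}x^{2^j}$.

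\section{Echo systems}\label{sec:echo}
An echo system reads an infinite sequence of bits from left to right. To \emph{fire at $s$} is to flip the bits at positions $s+1,s+2,s+4,s+8,\ldots$. If the sequence is written as a series in $x$, this adds $x^sz$. We use two systems. Each acts on the word that begins at its current position $t$.
\begin{center}
\begin{tabular}{l@{\quad}l@{\qquad}|@{\qquad}l@{\quad}l}
$\Ea$ & & $\Eb$ & \\ \hline
$0$ & advance 1 & $0$ & advance 1\\
$100$ & advance 3 & $10$ & advance 2\\
$101$ & advance 3, fire at $t+2$ & $110$ & advance 2, fire at $t+1$\\
$11$ & halt & $111$ & halt\\ \hline
\end{tabular}
\end{center}
The system starts at position $0$. An initial sequence is \emph{admissible} if it is a finite sum of terms $x^{t}z^N$, where $N$ is a power of two and $-N<t<-N/2$. Such a term is what remains of a firing at the negative position $t$.

\begin{theorem}\label{thm:echo}
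For each of $\Ea$ and $\Eb$, an algorithm maps a two-counter machine and its input to an admissible sequence on which the echo system halts if and only if the counter machine halts.
\end{theorem}

For the proof we cut the sequence into long blocks, numbered $1,2,3,\ldots$. A firing in block $n$ is heard in the blocks $n+2^j$. We first build gates inside the blocks. We then use the gates to open and close blocks, so that the open ones form a maze. A single pulse that travels through the maze simulates the counter machine.

\subsection{Signals}
A \emph{pattern} is a Laurent polynomial in $x$, which we also regard as the set of its exponents. It is \emph{quiet} if its exponents lie in $[-2,2]$ and are at least 3 apart (for $\Ea$) or 2 apart (for $\Eb$).

Let $U$ have exponents in $[-8,8)$. Run the system on $U$ from position $-8$, making only the flips at distance at most 16. We say that $U$ has \emph{response} $E$ if the run fires exactly at the positions in $E$, the pattern $E$ is quiet, and the run arrives at position 24 with only zeros ahead. Quiet patterns have response $0$. Both systems halt on $H=1+x+x^2$. The other responses that we need follow directly from the rules:
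\begin{center}
\begin{tabular}{c@{\quad}l@{\qquad}l@{\qquad}l}
 & pattern & response & ones left after the last firing\\ \hline
$\Ea$ & $x^{-2}+1+x^2$ & $1$ & $1,4,8,16$\\
$\Ea$ & $T_1=x^{-4}+x^{-2}+x^{-1}+x^4$ & $x^{-2}+x^2$ & $3,10,14,18$\\
$\Eb$ & $x^{-1}+1+x^2$ & $1$ & $1,4,8,16$\\
$\Eb$ & $x^{-1}+1$ & $1+x^2$ & $3,6,8,10,16,18$\\
$\Eb$ & $T_2=x^{-2}+x^{-1}+x$ & $x^{-1}$ & $0,3,7,15$\\ \hline
\end{tabular}
\end{center}

A \emph{site} is a positive integer. If $n-m$ is a power of two, then $m$ is a \emph{predecessor} of $n$, and $n$ is a \emph{successor} of $m$. A \emph{signal} $E$ assigns a pattern to each site, and $KE(n)$ is the sum of $E(m)$ over the predecessors $m$ of $n$. Sets of sites are identified with signals that take the values 0 and 1, so sum is symmetric difference and product is intersection. Let $\Lambda=\{1,2,4,8,\ldots\}$.

The \emph{available} signals form the smallest class that contains $\Lambda$ and is closed under addition, multiplication by $x^{\pm1}$, and the following \emph{gate rule}:
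\begin{quote}
if $U$ is available, and $U(n)+KE(n)$ has response $E(n)$ for every site $n$, then $E$ is available.
\end{quote}
Each of our proofs of availability gives an algorithm that writes down a derivation.

\begin{lemma}\label{lem:layout}
From a derivation of an available set $h$ one can compute an admissible sequence on which the echo system halts if and only if $h$ is nonempty.
\end{lemma}
\begin{proof}
Every available signal has the form $V\Lambda+\sum x^\pi E$, where $V$ is a pattern and each $E$ comes from the gate rule. We unfold the derivation into a finite tree, in which each node $\lambda$ has an input $U_\lambda$ and an output $E_\lambda$. The root has input $Hh$ and output $0$. For each term $x^\pi E$ of $U_\lambda$, the node $\lambda$ has two children, a \emph{feeder} $\mu$ and its \emph{partner} $\mu'$. Both have output $E$, and their input is the signal from which the gate rule gave $E$. Let $V_\lambda\Lambda$ be the remaining term of $U_\lambda$.

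\emph{Placement.} Choose $G$ so that $2^G/100$ exceeds the sum of 64, all the $|\pi|$ in the tree, and the absolute values of all exponents in the $V_\lambda$. Give the non-root nodes distinct positive multiples $i_\lambda$ of $G$, with $i_{\mu'}>i_\mu$. Let $N=2^m$, where $m$ is a still larger multiple of $G$. The root has offset $N/4$, and the children of $\lambda$ have offsets
\[
s_\mu=s_\lambda+\pi-2^{i_\mu},\qquad s_{\mu'}=s_\mu+2^{i_\mu+1}-2^{i_{\mu'}} .
\]
All offsets are within $N/16$ of $N/4$. Hence $D=\sum_\lambda x^{s_\lambda-N}V_\lambda z^N$ is admissible. Put $t(\lambda,n)=s_\lambda+(n-1)N$. We intend the system to fire the pattern $E_\lambda(n)$ at $t(\lambda,n)$, so consider
\begin{equation}\label{eq:total}
D+\sum_{\lambda,n}x^{t(\lambda,n)}E_\lambda(n)\,z^{32}.
\end{equation}
The sum consists of \emph{echoes}: for each \emph{delay} $2^j\ge32$, a copy of $E_\lambda(n)$ centred at $t(\lambda,n)+2^j$. We collect the terms of~\eqref{eq:total} as follows.
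\begin{itemize}
\item $D$ contributes $V_\lambda\Lambda(n)$ at $t(\lambda,n)$.
\item The echoes of $\lambda$ with delay at least $N$ contribute $KE_\lambda(n)$ there.
\item The echo of a feeder $\mu$ with delay $2^{i_\mu}$ contributes its term $x^\pi E(n)$ at its parent.
\item The echo of $\mu$ with delay $2^{i_\mu+1}$ and the echo of $\mu'$ with delay $2^{i_{\mu'}}$ cancel.
\end{itemize}
Thus~\eqref{eq:total} is the sum of the patterns $U_\lambda(n)+KE_\lambda(n)$, placed in the \emph{main windows} $t(\lambda,n)+[-8,24)$, and of the echoes not yet collected. Each of these echoes is a quiet pattern, and we give it the window $[-8,8)$ about its centre.

\emph{The windows are disjoint.} This is clear for two windows of the same node. Suppose that windows of nodes $\lambda,\lambda'$ with $s_\lambda<s_{\lambda'}$ meet. Let $\alpha,\beta\le N/2$ be their delays, where a main window has delay 0. Then $\alpha-\beta$ is within 32 of $s_{\lambda'}-s_\lambda$ modulo $N$, and hence also as an integer. Up to an error below $2^G/25$, the number $\alpha-\beta$ is therefore a sum of terms $\pm2^{i}$ or $\pm2^{i+1}$, with distinct multiples $i$ of $G$. There are at least as many terms as edges on the tree path from $\lambda$ to $\lambda'$.

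Let $2^a$ be the leading term. Then $\alpha$ is $2^{a+1}$ or $2^a$. In the first case $\beta=2^a$ and there is no second term. In the second case $\beta$ is the negative of the rest of the sum. As $\beta$ is 0 or a power of two, any second term is negative and there is no third. This leaves three possibilities.
\begin{itemize}
\item $\lambda$ is a feeder, $\lambda'$ is its parent, and $\alpha$ is $2^{i_\lambda}$ or $2^{i_\lambda+1}$.
\item $\lambda$ and $\lambda'$ are feeders with the same parent, and $\alpha=2^{i_\lambda}$.
\item $\lambda$ is a partner, $\lambda'$ is its parent or its feeder, and $\alpha=2^{i_\lambda}$.
\end{itemize}
(The only other path with two terms joins a node to its grandparent through two feeders, and there both terms are positive.) In each case the echo of $\lambda$ was collected above and has no window, a contradiction.

\emph{The run.} We claim that when the system arrives at a window, the sequence ahead is the sum of the contents of the remaining windows and of the terms $x^{t(\lambda,n)}E_\lambda(n)z^{32}$ for the remaining main windows. This holds at the start, by~\eqref{eq:total}. The latter terms begin beyond the end of the current window, so the system sees only that window's pattern. It passes over an echo without firing. In a main window of a non-root node it fires $E_\lambda(n)$, which removes the corresponding term. This preserves the claim. A main window of the root holds $Hh(n)$, and the system halts there exactly when $n\in h$.\qed
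\end{proof}

\subsection{Gates}
The next lemma is the last one that depends on the choice of echo system.

\begin{lemma}\label{lem:gate}
Let $f,g,r$ be available sets, and define a set $e$ by the recursion
\[
e=(g+Kf)(r+Ke).
\]
Suppose that $f$ is disjoint from $g\cup r$, and that no element of $f$ has a predecessor in $f\cup e$. Then $e$ is available.
\end{lemma}
\begin{proof}
Note that $e$ is disjoint from $f$. For $\Ea$ put $S=x^{-2}+x^2$, and take
\[
U=Sg+r+T_1f,\qquad E=e+Sf.
\]
On $f$ the pattern $U+KE$ is $T_1$. Elsewhere it is $S(g+Kf)+(r+Ke)$. In both cases its response is $E$. So $E$ is available, and so is $e=E+Sf$.

For $\Eb$ let $\eta$ be either $0$ or $r$, and define $a_\eta=e(1+\eta+Ka_\eta)$. Take
\[
U_\eta=x^{-1}g+r+x^2\eta+T_2f,\qquad E_\eta=e+x^2a_\eta+x^{-1}f.
\]
On $f$ the pattern $U_\eta+KE_\eta$ is $T_2$. Elsewhere it is
\[
x^{-1}(g+Kf)+(r+Ke)+x^2(\eta+Ka_\eta).
\]
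In both cases its response is $E_\eta$. The set $d=a_0+a_r$ satisfies the recursion $d=e(r+Kd)$. So does $e$, and hence $d=e$. Therefore $e=x^{-2}(E_0+E_r)$ is available.\qed
\end{proof}

When $f$ is empty we write $e=W(g,r)$. Two cases will be used often.
\begin{itemize}
\item A set $g$ is \emph{independent} if none of its elements is a predecessor of another. Then $W(g,r)=g\cap r$. So the intersection and the union of an available independent set with any available set are available.
\item Let $n_0,n_1,\ldots$ be a finite or infinite sequence in $g$ in which $n_{i+1}$ is the only successor of $n_i$ in $g$, and the last term, if there is one, has no successor in $g$. Then $W(g,\{n_0\})=\{n_0,n_1,\ldots\}$. We call this \emph{following a path}.
\end{itemize}

A set $\Gamma$ is \emph{thin} if each of its elements has at most one predecessor in $\Gamma$. The \emph{depth} of an element is the number of steps in its chain of predecessors in $\Gamma$. A set of non-negative integers is \emph{simple} if it is ultimately periodic with period a power of two. Finite sets are simple.

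\begin{lemma}\label{lem:thin}
Let $\Gamma$ be thin and available. For every simple $A$, the elements of $\Gamma$ with depth in $A$ form an available set. The intersection of $\Gamma$ with any available set is available.
\end{lemma}
\begin{proof}
Put $c_0=\Gamma$ and $c_{i+1}=W(\Gamma,c_i)$. As a function of depth, $c_i$ has generating series $(1+\xi)^{-i-1}$. For $i<2^k$ these span all sequences of period $2^k$. Hence each class of depths modulo $2^k$ is available.

Let $C_i$ be the class of depth $i$ modulo 4, and $\Gamma_i$ the set of depth exactly $i$. Then
\[
\Gamma_0=C_3+C_0+W(C_3+C_0,C_3),\qquad \Gamma_{i+1}=\Gamma_i+W(\Gamma_i+C_{i+1},\Gamma_i).
\]
This proves the first statement. The second holds because $\Gamma$ is the disjoint union of the independent sets $C_0,\ldots,C_3$.\qed
\end{proof}

\subsection{Sites with at most three ones}
We write $\site{k}=2^k$, $\site{k,j}=2^k+2^j$ and $\site{l,k,j}=2^l+2^k+2^j$. The set $\Lambda$ is thin and $\site{k}$ has depth $k$. So $\{\site{k}:k\in A\}$ is available for each simple $A$.

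\begin{lemma}\label{lem:pairs}
Let $P\ge8$ be a power of two. Let $A$ and $B$ be simple sets contained in residue classes $a$ and $b$ modulo $P$, with $a-b\not\equiv0,\pm1,\pm2$. Then the set $h=\{\site{k,j}:k\in A,\ j\in B\}$ is available.
\end{lemma}
\begin{proof}
In Lemma~\ref{lem:gate} take $f=\{\site{k}:k\in A\}$, $r=\{\site{j}:j\in B\}$ and $g=\{\site{j},\site{j+1}:j\in B\}$. We check that $e=g+h$ solves the recursion. The set $g+Kf$ consists of $g$, the sites $\site{k+1}$ with $k\in A$, and the sites $\site{k,i}$ with $k\in A$ and $i\notin A$.

The predecessors of $\site{i}$ with at most two ones are $\site{i-1}$ and $\site{i-1,i-2}$, and the latter is never in $e$. So $r+Ke$ is 1 on $g$ and 0 at $\site{k+1}$. Also no element of $f$ has a predecessor in $f\cup e$.

The predecessors of $\site{k,i}$ with at most two ones are $\site{k}$, $\site{i}$, $\site{k-1,i}$ and $\site{k,i-1}$. The first and third are not in $e$. The second is in $e$ exactly when $i\in B$ or $i-1\in B$, and the fourth exactly when $i-1\in B$. (If $i=k\pm1$, none of them is in $e$.) Thus $Ke=1$ at $\site{k,i}$ exactly when $i\in B$, as required.\qed
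\end{proof}

\begin{lemma}\label{lem:markers}
For $d\ge5$ and simple $A$, the set $M_d(A)=\{\site{k+d,k}:k\in A\}$ is available.
\end{lemma}
\begin{proof}
Take a power of two $P\ge2d+8$. Let $g$ consist of the sites with two ones whose exponents differ by $\pm d$ or $\pm(d+1)$ modulo $P$. By Lemma~\ref{lem:pairs}, $g$ and $\{\site{d,0}\}$ are available. Following the path from $\site{d,0}$ in $g$ gives
\[
\site{d,0},\ \site{d+1,0},\ \site{d+1,1},\ \site{d+2,1},\ \ldots .
\]
This set is thin, and $\site{k+d,k}$ has depth $2k$. Apply Lemma~\ref{lem:thin}.\qed
\end{proof}

We shall use the fact that a sum of four signed powers of two, whose exponents are at least 2 apart, is not a sum of three or fewer signed powers of two. This is the minimality of the non-adjacent form~\cite{Reitwiesner}.

\begin{lemma}\label{lem:triples}
Let $d\ge5$ and $c\ge1$, and let $A$ and $B$ be simple, with $k\ge c+2$ for all $k\in A$. Then
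\[
\{\site{k+d,k,j}: k\in A,\ j\in B,\ j\le k-c\}
\]
is available, and so is its subset with $j=k-c$.
\end{lemma}
\begin{proof}
We may assume that $A$ lies in one residue class modulo a power of two $P\ge2(d+c)+8$. Put $f=M_d(A)$, and call $\{n+2^j:j\ge0\}$ the \emph{ray} of $n\in f$. The difference of two distinct elements of $f$ is not a sum of three or fewer signed powers of two. Hence the rays are disjoint, and their union is $Kf$. It is thin, and $n+2^j$ has depth $j$. Also no element of $f$ has a predecessor in $f\cup Kf$.

We first show that $Kf$ is available. One of the sets $A$ and $A+d$, call it $A'$, avoids the classes $0,\pm1,\pm2$ modulo $P$. By Lemma~\ref{lem:pairs}, $g=\{\site{l,0}:l\in A'\}$ is available. All $n\in f$, and all $2^l$ with $l\in A'$, are multiples of 4. Comparing residues modulo 4 gives the following.
\begin{itemize}
\item An element of $g$ is not in $f\cup Kf$, and has no predecessor in $g\cup Kf$.
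\item An element of $f$ has no predecessor in $g$.
\item The site $n+2^j$ has one predecessor in $g$ if $j=0$, and none otherwise.
\end{itemize}
So Lemma~\ref{lem:gate} with $r=g$ yields $e=g+Kf$, and $Kf$ is available.

The same argument applies to $f'=M_{d+c}(A-c)$. The rays of $n\in f$ and $n'\in f'$ can meet only if $n-n'$ is a difference of two powers of two. This forces $n$ and $n'$ to have the same leading exponent. Then $n-n'=2^k-2^{k-c}$, and the rays meet only in $\site{k+d,k,k-c}$. So these sites form the available set $\Theta=Kf\cap Kf'$.

Let $\Gamma_0$ be the set of depth 0 in $Kf$. Then $\Theta+W(Kf,\Gamma_0+\Theta)$ consists of the sites of each ray with $j\le k-c$. It remains to impose $j\in B$, which Lemma~\ref{lem:thin} allows.\qed
\end{proof}

\subsection{Simulating two counters}
A \emph{clock machine} has configurations $(q,v,j)$ with $1\le j<v$. One of its finitely many states $q$ is halting, and the others are \emph{slow} or \emph{fast}. Its steps are
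\[
(q,v,j)\mapsto
\begin{cases}
(q^+,v+1,j+1)&\text{if $q$ is slow},\\
(q^+,v+1,j+2)&\text{if $q$ is fast and } j\le v-2,\\
(q^0,v+1,1)&\text{if $q$ is fast and } j=v-1,
\end{cases}
\]
where the states $q^+$ and $q^0$ depend only on $q$. The last kind of step is a \emph{reset}.

Clock machines simulate two-counter machines. Suppose that $j=1$, $v\ge2$ and $b$ divides $v$. The next reset is the $(v-1)$-th fast step. Let the control repeat a block of $a$ steps, of which $b$, including the last, are fast, but let it replace the very first fast step by a slow one. Then the reset comes after $av/b$ steps, so $v$ is multiplied by $1+a/b$. The choices $(a,b)=(1,1)$, $(2,1)$, $(5,2)$, $(4,3)$, $(6,1)$ give the factors $2$, $3$, $7/2$, $7/3$, $7$.

We store counters $c_1,c_2$ as $v=2^{c_1}3^{c_2}7^{k}$, starting with $k=1$. The control keeps track of $v$ modulo 6, so it knows which counters are zero. The five factors perform the two increments, the two decrements, and a test that finds zero. We may thus take a clock machine that starts with $v\ge7$ and $j=1$ in a non-halting state.

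\begin{proof}[of Theorem~\ref{thm:echo}]
Number the states $1,\ldots,M$. Let $p>8M+16$ be a power of two, and put $\gamma_q=4q+8$. The configuration $(q,v,j)$ is represented by the site
\[
\site{X,Y,J}=\site{pv+\gamma_q,\ pv,\ pj}.
\]
A step into state $q'$ is represented by a \emph{route}, along which the exponents rise one unit at a time.
\begin{enumerate}
\item If $q$ is fast, raise $J$ by $p/2$. In either case raise $Y$ to $pv+2$.
\item Raise $J$ to the next value congruent to $2q'$ modulo $p$. Raise $Y$ to $pv+4$.
\item Raise $X$ to $p(v+1)+\gamma_{q'}$. Raise $Y$ to $pv+6$.
\item Raise $J$ to the next multiple of $p$. Raise $Y$ to $p(v+1)$.
\end{enumerate}
For a reset, Stage 1 is different. Raise $J$ to $Y-1$, pass through the four \emph{special} sites
\begin{align*}
n_1&=\site{X+1,Y,Y-1},& n_2&=\site{X+1,Y+1},\\
n_3&=\site{X+1,Y+1,0},& n_4&=\site{X+1,Y+2,0},
\end{align*}
and go on to $\site{X+2,Y+2,0}$. Here $X=pv+\gamma_q$ and $Y=pv$. Each site on a route is a successor of the previous one, and the route ends at the site of the next configuration.

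Let $\Omega$ be the union of the routes from all configurations with $v\ge4$. Fix $q$, the kind of step, and a place along the route, and let $v$ and $j$ vary. The resulting set is independent. It is of the form in Lemma~\ref{lem:markers}, or in Lemma~\ref{lem:triples} with $c\le3p$. There are finitely many such sets, so $\Omega$ is available.

We claim that the only successor in $\Omega$ of a site on a route is the next site on the route, where the end of one route is continued by the next. The site of a halting configuration has no successor in $\Omega$.

Call a site \emph{even} if it has three exponents and all are even. At an even site of $\Omega$, the direction of the route is determined by the site itself.
\begin{itemize}
\item If $Y\equiv0 \pmod p$, then $X-Y$ determines $q$. For slow $q$ we raise $Y$. For fast $q$ we raise $J$, unless $J\equiv p/2$ and $Y-J>p/2$, in which case we raise $Y$.
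\item If $Y\equiv2$, then $X-Y+2$ is $\gamma_q$, or $\gamma_q+2$ in a reset. This determines $q'$. We raise $J$ unless $J\equiv2q'$, in which case we raise $Y$.
\item If $Y\equiv4$, then $J$ determines $q'$, and hence whether $X$ has reached its target.
\item If $Y\equiv6$, we raise $J$ unless $J\equiv0$. In all remaining cases we raise $Y$.
\end{itemize}
Every site of $\Omega$ that is neither even nor special has one odd exponent, and directly follows an even site in the prescribed direction. Call it a \emph{midpoint}. The only sites of $\Omega$ with exponent 0 are those of the forms $n_3$, $n_4$ and $\site{X+2,Y+2,0}$.

A successor in $\Omega$ of a site with three ones arises by doubling one of the ones. So a successor of an even site is the prescribed midpoint or has the form $n_4$. The latter would need $\site{X,Y+2,0}\in\Omega$, which is false.

From a midpoint, doubling the one with odd exponent continues the route. The exception is $\site{X,Y,Y-1}$, where it gives $\site{X,Y+1}\notin\Omega$. Doubling another one gives two odd exponents, and so must give $n_1$ or $n_3$. The midpoints that could lead to $n_1$ are $\site{X,Y,Y-1}$, as intended, and $\site{X+1,Y,Y-2}$, which is not in $\Omega$. Those that could lead to $n_3$ have exponent 0 and are not in $\Omega$.

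The unintended successors of $n_1$, $n_3$ and $n_4$ with at most three ones are
\begin{gather*}
\site{X+2,Y,Y-1},\quad \site{X+1,Y+1,Y-1},\quad \site{X+2,Y+1,0},\\
\site{X+1,Y+1,1},\quad \site{X+1,Y+3,0},\quad \site{X+1,Y+2,1},
\end{gather*}
and none is in $\Omega$. Finally, doubling a one of $n_2$ gives a site with two ones and an even exponent, which is not in $\Omega$. Adding a third one leaves two odd exponents, the smaller congruent to 1 modulo $p$, and only $n_3$ is of this form. This proves the claim.

The site of the initial configuration forms an available set, by Lemma~\ref{lem:triples}. Following the path from it in $\Omega$ gives an available set $e$, which traces the computation of the clock machine. The sites of halting configurations with $v\ge4$ form an available independent set. Its intersection $h$ with $e$ is nonempty exactly when the clock machine halts. Apply Lemma~\ref{lem:layout}.\qed
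\end{proof}

\section{Four small universal Turing machines}\label{sec:machines}
All four machines work in the same way. The tape holds a \emph{row} of cells, each storing a bit, followed by a short \emph{frontier} word and then blanks. A \emph{sweep} begins in state $u_1$ on the blank to the left of the row, and so does the computation. The machine creates one or two cells there and sends a bit into the old first cell. A cell that stores $c$ and receives $f$ then stores $c+f$, and sends $c+f$ to the right. The last cell sends its bit to the frontier, which may append cells to the row. The head then returns to the left end.

We write the bits sent across a cell boundary in successive sweeps as a series in $z$, called a \emph{stream}. Put $y=1+z$ and $w=1/y$, so that $x=zy$. A cell that initially stores $c$ turns a stream $G$ into $w(G+c)$. Let $S$ be the stream that enters the current first cell. If the row $c_1\cdots c_L$ were left alone, it would send the stream
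\begin{equation}\label{eq:row}
F=w^LS+c_1w^L+c_2w^{L-1}+\cdots+c_Lw .
\end{equation}
Suppose that the row sends $f$ in the next sweep, and that the frontier appends cells $a_1,\ldots,a_k$. Then the stream $F'$ of the new row, from the following sweep on, satisfies
\begin{equation}\label{eq:append}
F=f+z(a_1+a_2y+\cdots+a_ky^{k-1})+zy^kF'.
\end{equation}

An admissible sequence is a polynomial in $w$ without constant term, because
\[
x^tz^N=(1+w)^{N+t}w^{-2t-N}.
\]
By~\eqref{eq:row}, this is the kind of stream that a finite row can supply.

For each machine we define a series $D$ from $F$. We show that $D$ can start as any admissible sequence, and that it evolves as the unread part of the sequence in an echo system. Together with Theorem~\ref{thm:echo}, this proves Theorem~\ref{thm:main}. In the configurations below, the scanned square is underlined and $*$ is the last square of the row.

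\subsection{$U_{5,3}$}
\begin{table}[h]
\centering
\begin{tabular}{c@{\;\;}|@{\;\;}c@{\quad}c@{\quad}c@{\quad}c@{\quad}c}
 & $u_1$ & $u_2$ & $u_3$ & $u_4$ & $u_5$\\ \hline
$0$ & $0Lu_1$ & $0Ru_2$ & $1Ru_3$ & $1Lu_1$ & \\
$1$ & $1Lu_1$ & $1Ru_3$ & $0Ru_2$ & $bLu_1$ & $bLu_4$\\
$b$ & $0Ru_2$ & $0Lu_1$ & $1Ru_4$ & $1Ru_5$ & $0Lu_5$\\ \hline
\end{tabular}
\medskip
\caption{Instructions of $U_{5,3}$. The blank is $b$.}
\end{table}

A cell is a single square holding 0 or 1. The bits 0 and 1 are sent in states $u_2$ and $u_3$, and the head returns in $u_1$. At the left end the machine creates a cell 0 and sends 0, so $S=0$.

The frontier is empty, $bb0$ or $b0$. A bit 0 turns the first blank after the row into a cell 0. A bit 1 gives one of
\begin{align*}
u_3,\ {*}\,\ul{b}\,b\,b\ &\vdash^2\ u_5,\ {*}\,1\,1\,\ul{b}\ \vdash^3\ u_1,\ \ul{*}\,b\,b\,0,\\
u_3,\ {*}\,\ul{b}\,b\,0\ &\vdash^2\ u_5,\ {*}\,1\,1\,\ul{0}\quad\text{(halt)},\\
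u_3,\ {*}\,\ul{b}\,0\ &\vdash^3\ u_1,\ \ul{*}\,1\,1 .
\end{align*}
Starting from the empty frontier there are four cases. We put $D=F$, and apply~\eqref{eq:append} once for each sweep.
\begin{center}
\begin{tabular}{l@{\qquad}l@{\qquad}l}
bits sent & cells appended, by sweep & effect\\ \hline
$0$ & $0$ & $D=xD'$\\
$1,0,0$ & none, $0$, $00$ & $D=1+x^3D'$\\
$1,0,1$ & none, $0$, $11$ & $D=1+x^2+x^2z+x^3D'$\\
$1,1$ & halt & $D\equiv1+x \pmod{x^2}$\\ \hline
\end{tabular}
\end{center}
In the third case we used $z^2y(1+z^2)=x^2y$. In the four cases $D$, as a series in $x$, begins with $0$, $100$, $101$ and $11$. In the first three the frontier is empty again, and $D'$ is the sequence left after one step of $\Ea$. So $U_{5,3}$ simulates $\Ea$. By~\eqref{eq:row}, the initial row is the list of coefficients of $D$ as a polynomial in $w$.

\subsection{$U_{10,2}$}
\begin{table}[h]
\centering
\begin{tabular}{c@{\;}|@{\;}*{10}{c@{\;\;}}}
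 & $u_1$ & $u_2$ & $u_3$ & $u_4$ & $u_5$ & $u_6$ & $u_7$ & $u_8$ & $u_9$ & $u_{10}$\\ \hline
$0$ & $1Lu_2$ & $1Ru_5$ & $1Lu_1$ & $1Ru_6$ & $1Ru_3$ & $0Ru_7$ & $1Ru_8$ & $1Ru_9$ & $1Lu_{10}$ & $0Lu_6$\\
$1$ & $0Lu_2$ & $1Lu_1$ & $1Ru_5$ & $0Ru_1$ & $0Ru_4$ & $0Lu_1$ & $1Ru_1$ & & & $0Lu_{10}$\\ \hline
\end{tabular}
\medskip
\caption{Instructions of $U_{10,2}$. The blank is $0$.}
\end{table}

This machine follows $U_{5,3}$, with the word $1c$ for a cell that stores $c$ and the word $00$ for $b$. The bits 0 and 1 are sent in states $u_3$ and $u_4$, and the head returns in $u_1$. To see that the cells work, observe that
\[
u_3,\ \ul{1}\,c\ \vdash\ u_5,\ 1\,\ul{c},\qquad\qquad
u_4,\ \ul{1}\,c\ \vdash^3\ u_5,\ 1\,\ul{\bar c},
\]
where $\bar c=c+1$. State $u_5$ complements the new bit and sends that bit on. On the way back, $u_1$ restores it and $u_2$ crosses the leading 1.

At the left end the machine creates a cell that stores 1, and sends 1. Hence $S=1+zw(S+1)$, which gives $S=1$. At the frontier a bit 0 turns the first $00$ into the cell $10$. A bit 1 gives one of
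\begin{align*}
u_4,\ {*}\,\ul{0}0\,00\,00\ &\vdash^4\ u_9,\ {*}\,10\,11\,\ul{0}0\ \vdash^5\ u_1,\ \ul{*}\,00\,00\,10,\\
u_4,\ {*}\,\ul{0}0\,00\,10\ &\vdash^4\ u_9,\ {*}\,10\,11\,\ul{1}0\quad\text{(halt)},\\
u_4,\ {*}\,\ul{0}0\,10\ &\vdash^3\ u_1,\ {*}\,10\,1\ul{0}\ \vdash^4\ u_1,\ \ul{*}\,11\,11 .
\end{align*}
These are the actions of $U_{5,3}$, so $D=F$ evolves under $\Ea$. For large $L$, the initial row is the list of coefficients of $D+w^L$.

\subsection{$U_{3,4}$}\label{sec:34}
\begin{table}[h]
\centering
\begin{tabular}{c@{\;\;}|@{\;\;}c@{\quad}c@{\quad}c}
 & $u_1$ & $u_2$ & $u_3$\\ \hline
$0$ & $1Lu_1$ & $0Ru_2$ & \\
$1$ & $0Lu_1$ & $\tau Ru_1$ & $bLu_1$\\
$\tau$ & $1Ru_2$ & $\tau Ru_2$ & $1Lu_3$\\
$b$ & $\tau Lu_3$ & $0Lu_1$ & $1Ru_1$\\ \hline
\end{tabular}
\medskip
\caption{Instructions of $U_{3,4}$. The blank is $b$.}
\end{table}

A cell is again a square holding 0 or 1. A \emph{visit} to a square begins when the head enters it from the left, and ends when the head comes back in state $u_1$. The bit 1 is sent by one visit in $u_2$. The bit 0 is sent by a visit in $u_1$ followed by a visit in $u_2$.

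A visit in $u_1$ complements a cell. So when a cell that stores $c$ receives $f$, the visit in $u_2$ finds the symbol $c+f+1$. If this is 0, the head passes on in $u_2$, which sends 1. If it is 1, the head writes $\tau$ and visits the next square in $u_1$, then writes 1 and visits it in $u_2$, which sends 0. The final return complements the square and leaves $c+f$. Thus five instructions implement the cells. Note that a cell holds $\tau$ during its $u_1$-visit to the right, and the complement of its new bit during its $u_2$-visit.

At the left end the machine creates two cells 0 and sends 1. Hence $S=1+zw^2S$, which gives $S=y^2\varphi$, where
\[
\varphi=\frac{1}{1+x}=\frac{w^2}{1+w+w^2}.
\]
Call a configuration \emph{normal} if the frontier is empty and the last two cells store $1,0$. For a normal configuration we put $D=y^2(F+\varphi)$.

To start with a given admissible $D$, take a large $L\equiv2\pmod3$. By~\eqref{eq:row} we need
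\[
c_1w^L+\cdots+c_Lw=w^2D+(1+w^{L-2})\varphi .
\]
The right side is a polynomial in $w$ of degree at most $L$, and it is congruent to $w^2$ modulo $w^3$. So the required row exists and is normal.

Suppose that a normal row sends 1. Then a cell 0 is appended, and the configuration is normal again. We have $F=1+xF'$, and so $D=xD'$.

Suppose instead that it sends 0. Then the new bits of its last three cells are $1,0,0$, and the head reaches the blank as follows:
\[
u_1,\ 0\,1\,\tau\,\ul{b}\ \vdash^3\ u_1,\ \ul{0}\,b\,1\,\tau .
\]
The row has lost two cells, its last cell stores 1, and the frontier is $b1\tau$. If $G$ is the stream of the shortened row, then $F=zw^2G$.

If the shortened row now sends 0, the new bits of its last two cells are $1,0$, and
\[
u_1,\ 0\,\tau\,\ul{b}\,1\,\tau\ \vdash^2\ u_3,\ \ul{0}\,1\,\tau\,1\,\tau\quad\text{(halt)}.
\]
Here $F\equiv0$ and $D\equiv1+x$ modulo $x^2$. If it sends 1, the $b$ becomes 0. So the cells $0,1$ are appended, the frontier is $\tau$, and $G=1+x+zy^2G'$. In the third sweep we have
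\begin{align*}
\text{bit 0:}\quad & u_1,\ {*}\,\ul{\tau}\ \vdash^3\ u_1,\ \ul{*}\,0\,0,\quad\text{then}\quad u_2,\ {*}\,\ul{0}\,0\ \vdash^5\ u_1,\ \ul{*}\,1\,1\,0;\\
\text{bit 1:}\quad & u_2,\ {*}\,\ul{\tau}\ \vdash^7\ u_1,\ \ul{*}\,0\,1\,0 .
\end{align*}
Both results are normal. For bit 0, Equation~\eqref{eq:append} gives $G'=z^2+zy^3F'$, and so
\[
F=zw^2(1+x)+z^4+x^3F'.
\]
Since $(1+x^3)\varphi=1+z+z^4$, we obtain
\[
D=z(1+x)+y^3+x^3D'=1+x^3D'.
\]
For bit 1 we have $G'=1+x+zy^3F'$. This adds $y^2z^2(1+x+z^2)=x^2y$ to $D$, so $D=1+x^2+x^2z+x^3D'$. These are the same four cases as for $U_{5,3}$. Hence $U_{3,4}$ simulates $\Ea$.

\subsection{$U_{2,6}$}
\begin{table}[h]
\centering
\begin{tabular}{c@{\;\;}|@{\;\;}c@{\quad}c}
 & $u_1$ & $u_2$\\ \hline
$0$ & $1Lu_1$ & $0Ru_2$\\
$1$ & $0Lu_1$ & $bRu_1$\\
$b$ & $1Ru_2$ & $\sigma Lu_1$\\
$\sigma$ & $\rho Lu_1$ & $\nu Lu_1$\\
$\nu$ & $0Ru_2$ & $\sigma Ru_1$\\
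$\rho$ & & $1Ru_2$\\ \hline
\end{tabular}
\medskip
\caption{Instructions of $U_{2,6}$. The blank is $b$.}
\end{table}

The cells work as in Section~\ref{sec:34}, with the blank in the role of $\tau$. At the left end the machine creates one cell 0 and sends 1. Hence $S=1+zwS$, which gives $S=y$. The frontier is $\sigma$, $\nu$ or $\rho0\sigma$. It reacts to the two bits as follows.
\begin{align*}
\text{bit 0:}\quad & u_1,\ {*}\,\ul{\sigma}\ \vdash\ u_1,\ \ul{*}\,\rho,\quad\text{then}\quad u_2,\ {*}\,\ul{\rho}\ \vdash^3\ u_1,\ \ul{*}\,0\,\sigma;\\
& u_1,\ {*}\,\ul{\nu}\ \vdash^3\ u_1,\ \ul{*}\,1\,\sigma,\quad\text{then}\quad u_2,\ {*}\,\ul{1}\,\sigma\ \vdash^7\ u_1,\ \ul{*}\,0\,0\,\sigma;\\
& u_1,\ {*}\,\ul{\rho}\,0\,\sigma\quad\text{(halt)}.\\[1ex]
\text{bit 1:}\quad & u_2,\ {*}\,\ul{\sigma}\ \vdash\ u_1,\ \ul{*}\,\nu;\\
& u_2,\ {*}\,\ul{\nu}\ \vdash^5\ u_1,\ \ul{*}\,\rho\,0\,\sigma;\\
& u_2,\ {*}\,\ul{\rho}\,0\,\sigma\ \vdash^5\ u_1,\ \ul{*}\,0\,1\,\nu .
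\end{align*}
Put $D=F$ when the frontier is $\sigma$, and $D=1+zF$ when it is $\nu$. Equation~\eqref{eq:append} gives the following.
\begin{center}
\begin{tabular}{c@{\quad}l@{\quad}l@{\quad}c@{\quad}l}
frontier & bits sent & appended & new frontier & effect\\ \hline
$\sigma$ & $0$ & $0$ & $\sigma$ & $D=xD'$\\
$\sigma$ & $1$ & none & $\nu$ & $D=D'$\\
$\nu$ & $0$ & $00$ & $\sigma$ & $D=1+x^2D'$\\
$\nu$ & $1,1$ & none, $01$ & $\nu$ & $D=1+x+xz+x^2D'$\\
$\nu$ & $1,0$ & halt & & $D\equiv1+x+x^2\pmod{x^3}$\\ \hline
\end{tabular}
\end{center}
In the fourth line $F=1+z+z^2y+x^2F'$. Hence $D=1+x+xz^2+x^2(1+D')$, and $xz^2+x^2=xz$. As $D'$ begins with 1, the sequence $D$ begins with $110$.

The second line leaves $D$ unchanged and never occurs twice in succession. The other lines are the four rules of $\Eb$. So $U_{2,6}$ simulates $\Eb$. We start it with frontier $\sigma$ and, for large $L$, with the row given by the coefficients of $D+w^{L-1}$. This completes the proof of Theorem~\ref{thm:main}.

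\begin{remark}
The result of the computation is also left on the tape. Let the clock machine enter its halting state by a reset, at the site $n=\site{pv+\gamma_q,pv,p}$. The final row then has $\kappa Nn+O(N)$ cells, where $\kappa=3$ for $U_{3,4}$ and $\kappa=2$ for the other machines. So $v$, and with it the final counters, can be read from the length of the row.
\end{remark}

\section{Discussion on lower bounds}
Standard machines have a decidable halting problem for the pairs $(2,2)$~\cite{Kudlek,Pav73}, $(3,2)$~\cite{Pav78} and $(1,n)$~\cite{Herman}, and trivially for $(n,1)$. Pavlotskaya~\cite{Pav73} stated the same for $(2,3)$ without publishing a proof. Our machines have finite inputs and halt, so these bounds concern the same model as Theorem~\ref{thm:main}. For example, the least number of symbols of a 3-state universal machine is now known to be 3 or 4.

Counting $(2,3)$ as settled, there were 39 pairs between the lower bounds and the published machines. Ten remain:
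\[
(2,4),\quad (2,5),\quad (3,3),\quad (4,3),\quad\text{and}\quad (m,2)\ \text{ for } 4\le m\le9 .
\]
With the same convention, the least state-symbol product of a universal machine is 8, 9, 10 or 12.

We do not know whether our machines can simulate Turing machines in polynomial time. The construction above is slow because it uses only blocks whose numbers have at most three ones in binary. It would be of interest to know whether an echo system can keep a positive fraction of its blocks at work.

\end{document}
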